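\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\nrm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Diag}{\textnormal{\textsc{Diag}}}
\newcommand{\Compress}{\textnormal{\textsc{Compress}}}
\newcommand{\Build}{\textnormal{\textsc{Build}}}
\newcommand{\Report}{\textnormal{\textsc{Report}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}

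\title{Faster Algorithms for Maintaining Eigenvalues under Rank-One Updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of maintaining the eigenvalues of an $n\times n$ symmetric matrix $A$ under arbitrary rank-one updates. To our knowledge, the best update time for a $1+\eps$ approximation of the spectral norm was $\Ot(n^2)$, the cost of starting over. Adil and Saranurak (ICALP 2025) broke this bound for updates that only decrease a positive semidefinite matrix, and left the incremental and fully dynamic settings open.

We use the idea of Kacham and Woodruff (2024) of working at different block sizes and paying for each block with fast matrix multiplication. It leads to a fully dynamic algorithm with worst-case update time $\Ot(n^{\omega-1+\eta}/\eps^3)$ for any $\eta>0$, where $\omega-1\le 5/4$. In this time the algorithm approximates \emph{all} eigenvalues up to $\eps\|A\|_2$, and \emph{every} unitarily invariant norm up to a factor $1\pm\eps$. It tolerates adaptive adversaries and uses only polylogarithmically many bits per number. For incremental updates $A\gets A+v_tv_t^\top$ we also maintain an approximate top eigenvector, in total time $\Ot(\sum_t\nnz(v_t)+n^{\omega+\eta}/\eps^5)$.
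\end{abstract}

\section{Introduction}
Many matrices that arise in computation change by one rank-one term at a time. Adding or deleting a data point is a rank-one update of a second moment matrix. Replacing a row of a matrix, or all the edges at a vertex of a graph, amounts to a constant number of such updates. In the \emph{dynamic eigenvalue problem} we are given a symmetric $n\times n$ matrix $A_0$, followed by updates
\[
A_t=A_{t-1}+c_tv_tv_t^\top,\qquad t=1,2,\ldots,
\]
and we must report on the spectrum of $A_t$ before seeing the next update. The problem is \emph{incremental} if all $c_t>0$, \emph{decremental} if all $c_t<0$, and \emph{fully dynamic} if both signs occur.

The most basic task is to approximate the spectral norm $\|A_t\|_2$ within a factor $1\pm\eps$. One may also ask for the Schatten-$p$ norm $\|A_t\|_{S_p}=(\sum_i\sigma_i(A_t)^p)^{1/p}$, for the error of the best rank-$k$ approximation, or for all the eigenvalues. An update has only $n+1$ entries, but multiplying $v_t$ by a dense $n\times n$ matrix already takes $n^2$ operations. The question is whether the update time can be truly subquadratic. There are three lines of earlier work, summarized in Table~\ref{tab:summary}.

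\begin{table}[b]
\centering\small
\begin{tabular}{llll}\toprule
 & Updates & Output & Update time\\\midrule
Secular equation \cite{BNS78,GE95} & any & all eigenvalues & $n^2$\\
Dynamic inverse \cite{BNS19,Uzn26} & one entry & top eigenvalue & $n^{1.31}$\\
Krylov iteration \cite{MM15} & any & top eigenpair & $n^2$\\
Adil and Saranurak \cite{AS25} & decremental, $A_t\succeq0$ & top eigenpair & $\nnz(v_t)$, amortized\\
Sketching \cite{AN13,SW23} & any & all eigenvalues $\pm\,\eps\|A_t\|_F$ & $n$\\
Theorem~\ref{thm:main} & any & all eigenvalues $\pm\,\eps\|A_t\|_2$ & $n^{\omega-1}\le n^{1.25}$\\\bottomrule
\end{tabular}
\caption{Update times, omitting factors $\poly(1/\eps)$ and $n^{o(1)}$.}
\label{tab:summary}
\end{table}

\subparagraph*{Algebraic Algorithms.} Bunch, Nielsen and Sorensen \cite{BNS78} update an eigendecomposition by solving the secular equation. With the fast multipole method this takes $\Ot(n^2)$ operations \cite{GE95}. Frandsen and Sankowski \cite{FS11} maintain the characteristic polynomial of a generic matrix in $\Ot(n^2)$ operations. When an update touches only one entry or one column, the dynamic inverse algorithms of van den Brand, Nanongkai and Saranurak \cite{BNS19} are subquadratic. For general rank-one updates, a truly subquadratic algorithm with high accuracy would refute the Online Matrix-Vector (OMv) conjecture \cite{HKNS15}; see Appendix~\ref{app:omv}.

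\subparagraph*{Iterative Algorithms.} Running a Krylov method from scratch after every update costs $\Ot(n^2/\sqrt\eps)$ \cite{MM15}. Adil and Saranurak \cite{AS25} made the power method dynamic for positive semidefinite matrices under decremental updates from an oblivious adversary. Their amortized time is $\Ot(\nnz(v_t)\poly(1/\eps))$. They ask what can be done in the incremental and fully dynamic settings.

\subparagraph*{Sketching Algorithms.} A linear sketch of size $\poly(1/\eps)$ is cheap to update and gives the eigenvalues up to $\eps\|A_t\|_F$ \cite{AN13,SW23}. This error can exceed $\eps\|A_t\|_2$ by a factor $\sqrt n$. A linear sketch that approximates the spectral norm within a constant factor must have dimension $\Omega(n^2)$ \cite{LW16}.

\subparagraph*{Our Improvements.} Our starting point is the work of Kacham and Woodruff \cite{KW24} on static Schatten-$p$ low rank approximation. Following Bakshi, Clarkson and Woodruff \cite{BCW22}, they run an algorithm at two block sizes and treat flat and non-flat spectra differently. Their key observation is that a wide block of matrix-vector products is much cheaper per vector than a single product. Block sizes should therefore be chosen to minimize time, even if the number of products goes up. A block of $n$ vectors costs only $n^{\omega-1}$ per vector, where $\omega$ is the matrix multiplication exponent.

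A dynamic algorithm cannot wait for a block to fill. We show that the flat parts of the spectrum let it answer from a smaller matrix while it waits. Suppose we want to survive the next $w$ updates without knowing them. Keep the $w$ eigenvalues of largest magnitude, and round the others to relative accuracy $\eps$. The rounded eigenvalues form $\Ot(1/\eps)$ groups. A small group is kept as it is. On a large group the matrix is a multiple of the identity, so the coming updates interact with it only through the inner products of their projections onto it. An oblivious subspace embedding with $\Ot(w/\eps^2)$ rows preserves these inner products. We are left with an instance of \emph{the same problem} in dimension $\Ot(w/\eps^3)$.

We apply this reduction recursively, at the block sizes $w=\ldots,16,8,4$. The instance with block size $w$ is rebuilt from the next larger one every $\Theta(w)$ updates, using a few block products and one diagonalization. Thus an update vector meets a large matrix only as part of a wide block. All of the saving comes from fast matrix multiplication: with $\omega=3$ we would be back at $n^2$.

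Several ingredients are known. Discarding repeated eigenvalues for a \emph{known} update is the classical deflation step of \cite{BNS78}. Recursively shrinking an instance for a \emph{known} sequence of updates is standard in offline dynamic algorithms \cite{Epp94}. The embedding is what removes the need to know the updates. Our rebuilding schedule is in the style of \cite{BS80}, and we handle adaptive adversaries by the union bound over computation paths of \cite{BJWY20}.

\subparagraph*{Numerically Stable Algorithms.} The stability analysis in \cite{KW24} avoids comparing individual computed vectors with exact ones. We avoid this too. Each level takes the matrix actually computed by the level above as its exact input, so errors add up over $O(\log n)$ levels and do not grow with $t$. The error at time $t$ is relative to $A_t$, even if much larger terms were inserted and then deleted.

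\subsection{Our Results}
Below, $\eta>0$ is an arbitrary constant. The recent preprint \cite{OAI26} proves $\omega\le9/4$, and our update time is subquadratic with any bound $\omega<3$.

\begin{theorem}[Informal, Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
After $\Ot(n^{\omega+\eta})$ preprocessing, a symmetric matrix can be maintained under arbitrary rank-one updates in $\Ot(n^{\omega-1+\eta}/\eps^3)$ worst-case bit operations per update. After each update, with high probability, we obtain all eigenvalues up to $\eps\|A_t\|_2$ and all unitarily invariant norms up to a factor $1\pm\eps$.
\end{theorem}

The same bound holds if the updates depend on the rounded estimates of one norm. If they depend on the whole rounded spectrum, $\eps^3$ becomes $\eps^4$. For an additional $\Ot(nk^{\omega-1+\eta})$ time per update we get relative error for each of the top $k$ singular values and for the optimal rank-$k$ Schatten-$p$ error, up to a negligible additive term.

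\begin{theorem}[Informal, Theorem~\ref{thm:incremental}]
Under updates $A_t=A_{t-1}+v_tv_t^\top$ of a positive semidefinite matrix, chosen by an adaptive adversary, a $(1-\eps)$-approximate top eigenvector can be maintained in total time $\Ot(\sum_t\nnz(v_t)+n^{\omega+\eta}/\eps^5)$.
\end{theorem}

Two things remain open. In the fully dynamic setting we maintain eigenvalues but not an explicit eigenvector. Also, we do not prove that the exponent $\omega-1$ is optimal, although it is a natural limit for the whole spectrum. A symmetric matrix $A$ with columns $a_i$ satisfies
\[
4A=\sum_i\big[(e_i+a_i)(e_i+a_i)^\top-(e_i-a_i)(e_i-a_i)^\top\big].
\]
So a smaller amortized exponent, starting from the zero matrix, would approximate all eigenvalues of a \emph{static} matrix up to $\eps\|A\|_2$ faster than matrix multiplication. We know of no such algorithm.

\subsection{Implications to Practice}
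Our bounds are asymptotic, and we have run no experiments. Strassen's algorithm already gives the exponent $1.81$, but the factor $\eps^{-3}$ and the logarithms are large. The feature most likely to matter in practice is that each answer is read from a very small matrix. Almost all other work consists of block operations that can run in the background.

\section{Preliminaries}
\subsection{Notation}
The eigenvalues of a Hermitian matrix are $\lambda_1\ge\lambda_2\ge\cdots$ and its singular values are $\sigma_1\ge\sigma_2\ge\cdots$. We write $X^*$ for the conjugate transpose and $X\oplus Y$ for a block diagonal matrix. The symbol $\nrm{\cdot}$ denotes any unitarily invariant norm on $n\times n$ matrices, normalized so that $\nrm{e_1e_1^\top}=1$. Smaller matrices are padded with zeros. We put
\[
\tau_k(X)=\min_{\rank Y\le k}\nrm{X-Y}.
\]
By Mirsky's theorem this is the norm of $X$ after its $k$ largest singular values are removed.

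\begin{fact}[see \cite{Bha97,HJ13}]\label{fact:norms}\leavevmode
\begin{enumerate}
\item The norm $\nrm{X}$ is monotone in the singular values of $X$. Moreover $\|X\|_2\le\nrm X\le\|X\|_{S_1}$ and $\nrm{PXQ}\le\|P\|_2\|Q\|_2\nrm X$.
\item We have $\tau_k(PXQ+E)\le\|P\|_2\|Q\|_2\tau_k(X)+\nrm E$ and $\tau_k(X)\le\tau_k(X\oplus Y)$. If $\rank\Delta\le w$, then $\tau_{k+w}(X)\le\tau_k(X+\Delta)$.
\item (Lidskii, Mirsky) If $X,Y$ are Hermitian, then $\nrm{\diag(\lambda_i(X)-\lambda_i(Y))}\le\nrm{X-Y}$.
\item (Ostrowski) If $X$ is Hermitian and $F$ is invertible, then $\lambda_i(FXF^*)=\theta_i\lambda_i(X)$ for some $\theta_i$ between the extreme eigenvalues of $F^*F$.
\end{enumerate}
\end{fact}

A matrix $S$ is a \emph{$\delta$-embedding} of a subspace $\calU$ if $|\|Sx\|_2^2-\|x\|_2^2|\le\delta\|x\|_2^2$ for all $x\in\calU$.

\begin{fact}[{\cite[Theorem 4.6.1]{Ver18}}]\label{fact:embed}
There is a constant $C_0$ with the following property. Let $\delta,\rho\in(0,1/2]$, and let $S$ have $r\ge C_0\delta^{-2}(w+\log(1/\rho))$ rows of independent uniform entries $\pm1/\sqrt r$. Then $S$ is a $\delta$-embedding of any fixed subspace of dimension at most $w$ with probability at least $1-\rho$.
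\end{fact}
For a complex subspace, apply the real statement to the span of the real and imaginary parts of its vectors, which has dimension at most $2w$.

\subsection{The Dynamic Model}
The scalars $c_t$ and the entries of all $v_t$ and $A_t$ are integers of absolute value at most $2^\beta$. We assume $n\ge2$. The parameter $\eps\in(0,1/2]$ is the relative accuracy, and $\xi\in(0,1/2]$ bounds both a small additive error and the failure probability. Time is measured in bit operations. The notation $\Ot$ hides factors polynomial in $\beta$ and $\log(n/\eps\xi)$.

A \emph{$b$-bit adversary} receives, after each output, a string of $b$ bits that is a function of the outputs so far. It chooses the next update from these strings and its own random coins. The case $b=0$ is the oblivious adversary. Throughout we fix
\begin{equation}\label{eq:params}
L=\lceil\log_2n\rceil+1,\qquad \delta=\text{the largest power of two}\le\frac{\eps}{20L},\qquad \gamma=\min\Big(\delta,\frac{\xi}{10Ln}\Big).
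\end{equation}

\subsection{Fast Rectangular Matrix Multiplication}\label{sec:fmm}
Consider a matrix product in which one dimension is at most $n$ and the other two are at most $M\le n$. Splitting it into square products shows that it takes $O(nM^{\omega-1+\eta})$ arithmetic operations. The exponent $\omega$ is the same over $\mathbb Q$ and $\C$, and the recursion has depth $O(\log n)$. Hence products of matrices with $\Ot(1)$-bit dyadic entries can be computed \emph{exactly} in $\Ot(nM^{\omega-1+\eta})$ bit operations. Appendix~\ref{app:diag} derives the following lemma from known eigensolvers.

\begin{lemma}\label{lem:diag}
Let $B$ be an $m\times m$ Hermitian matrix, $m\le n$, with $\Ot(1)$-bit dyadic entries. A routine $\Diag(B)$ uses $\Ot(m^{\omega+\eta})$ bit operations and returns an $m\times m$ matrix $V$ and a real diagonal matrix $D$. With probability at least $1-\xi/(2L)$ it \emph{succeeds}, meaning that
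\[
\|V^*V-I\|_2\le\gamma\quad\text{and}\quad\|V^*BV-D\|_2\le\gamma .
\]
In all cases $\|V\|_2\le2$ and $\|D\|_2\le2\|B\|_2+1$, and the entries of $V$ and $D$ are dyadic with $O(\log(n(1+\|B\|_2)/\gamma))$ bits.
\end{lemma}

\section{Dynamic Eigenvalues using Fast Matrix Multiplication}\label{sec:main}
\subsection{Compressing Flat Parts of the Spectrum}
Fix a rank parameter $0\le k\le n$. The case $k=0$ already gives the first theorem of the introduction. For a block size $w$, let $r(w)$ be the least power of four that is at least $C_1\delta^{-2}(1+b)w\log(n/\xi)$, where $C_1$ is a large constant. Algorithm~\ref{alg:compress} replaces a matrix $B$ by a small matrix $C'$ and a multiset $h'$ of \emph{frozen} eigenvalues. It also returns a linear map $\Phi$ that carries future updates of $B$ to updates of $C'$.

\begin{algorithm}[ht]
\caption{$\Compress(B,w)$}\label{alg:compress}
\DontPrintSemicolon
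\KwIn{An $m\times m$ Hermitian matrix $B$ with $m\le n$, and a block size $w$}
\KwOut{A diagonal matrix $C'$, a matrix $\Phi$ and a multiset $h'$}
$(V,D)\gets\Diag(B)$ and $r\gets r(w)$\;
$H\gets$ the indices of the $\min(m,k+w)$ largest $|D_{ii}|$\;
$\mu\gets\max_{i\notin H}|D_{ii}|$, or $0$ if there is no such $i$; $\widetilde D\gets D$\;
\For{$i\notin H$}{
\lIf{$|D_{ii}|\le\delta\mu/n$}{$\widetilde D_{ii}\gets0$}
\lElse{round $\widetilde D_{ii}$ towards zero to a multiple of $\delta2^e$, where $2^e\le|D_{ii}|<2^{e+1}$}
}
Partition the indices outside $H$ into groups $G$ according to the value $a_G$ of $\widetilde D_{ii}$\;
$S_G\gets$ an $r\times|G|$ matrix of independent signs $\pm1/\sqrt r$ if $|G|>r$, and $S_G\gets I_{|G|}$ otherwise\;
$C'\gets D_{H,H}\oplus\bigoplus_G a_GI_{\min(|G|,r)}$ and $\Phi\gets\big(I_{|H|}\oplus\bigoplus_GS_G\big)V^*$\;
$h'\gets$ the multiset with $\max(0,|G|-r)$ copies of $a_G$ for each $G$\;
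\end{algorithm}

The entries rounded on the ``else'' line lie in at most $\log_2(n/\delta)+2$ dyadic ranges. Each range gives $1/\delta$ values of each sign. So there are at most $K=1+2\delta^{-1}(\log_2(n/\delta)+2)$ groups, and
\begin{equation}\label{eq:dim}
\dim C'\le k+w+Kr(w)\le k+\Gamma w/4,
\end{equation}
where
\[
\Gamma=4+16C_1K\delta^{-2}(1+b)\log(n/\xi)=\Ot\big((1+b)/\eps^3\big).
\]

\begin{definition}
For $n\times n$ Hermitian matrices, write $Z\to Z'$ if there is an $n\times n$ matrix $F$ with $e^{-3\delta}I\preceq F^*F\preceq e^{3\delta}I$ such that, for every norm $\nrm\cdot$,
\[
\nrm{Z'-FZF^*}\le5\delta\,\tau_k(Z)+3n\gamma .
\]
\end{definition}

\begin{lemma}\label{lem:compress}
Let $\calU\subseteq\C^m$ have dimension at most $w$. In a run of $\Compress(B,w)$, let $\calU_G$ be the projection of $V^*\calU$ onto the coordinates in $G$. Suppose that $\Diag$ succeeds and that each $S_G$ is a $\delta$-embedding of $\calU_G$. Then, for every Hermitian $\Delta$ with range in $\calU$ and every multiset $h$ of $n-m$ real numbers,
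\[
(B+\Delta)\oplus\diag(h)\ \to\ (C'+\Phi\Delta\Phi^*)\oplus\diag(h\cup h').
\]
\end{lemma}
The lemma assumes no bound on the norm of $\Delta$.
\begin{proof}
Put $\Delta'=V^*\Delta V$ and $X=D+\Delta'$. Since $\Diag$ succeeds,
\begin{equation}\label{eq:X}
X=V^*(B+\Delta)V+E_0,\qquad\nrm{E_0}\le n\gamma .
\end{equation}
Let $\tau=\tau_{k+w}(D)$, which is the norm of the part of $D$ outside $H$. As $\rank\Delta'\le w$, Fact~\ref{fact:norms} gives
\begin{equation}\label{eq:tau}
\mu\le\tau\le\tau_k(X)\le(1+\gamma)\tau_k(B+\Delta)+n\gamma .
\end{equation}
The entries of $D$ that are set to zero have total absolute value at most $\delta\mu$. Every other entry outside $H$ changes by at most $\delta|D_{ii}|$. Therefore $\nrm{\widetilde D-D}\le2\delta\tau$.

Pad each $S_G$ with zero rows to get a square matrix $\bar S_G$, and let $\bar S=I_{|H|}\oplus\bigoplus_G\bar S_G$. The zero rows correspond to the frozen eigenvalues. Up to a permutation of the coordinates,
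\begin{equation}\label{eq:pad}
(C'+\Phi\Delta\Phi^*)\oplus\diag(h')=\widetilde D+\bar S\Delta'\bar S^* .
\end{equation}
Let the columns of $Y_G$ be an orthonormal basis of $\calU_G$. Take the polar decomposition $\bar S_GY_G=W_GP_G$, where $W_G$ has orthonormal columns and $P_G\succ0$. The embedding property says that $\|P_G^2-I\|_2\le\delta$. Define
\[
T_G=Y_GP_GY_G^*+(I-Y_GY_G^*),
\]
and choose a unitary $O_G$ with $O_GY_G=W_G$. Then $\bar S_G$ and $O_GT_G$ agree on $\calU_G$. If $\calU_G=\{0\}$, take $O_G=T_G=I$.

Let $T=I_{|H|}\oplus\bigoplus_GT_G$ and $O=I_{|H|}\oplus\bigoplus_GO_G$. Then $\|T^2-I\|_2\le\delta$, and $\bar S$ agrees with $OT$ on $V^*\calU$, which contains the range of $\Delta'$. Both $O$ and $T$ commute with $\widetilde D$, because $\widetilde D$ is scalar on each group. Hence
\[
\widetilde D+\bar S\Delta'\bar S^*=O(\widetilde D+T\Delta'T)O^*=(OT)X(OT)^*+OE_1O^*,
\]
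where
\[
E_1=\widetilde D-TDT=(I-T^2)\widetilde D+T(\widetilde D-D)T .
\]
The matrix $I-T^2$ vanishes on $H$, and $|\widetilde D_{ii}|\le|D_{ii}|$ for all $i$. So $\nrm{E_1}\le\delta\tau+(1+\delta)2\delta\tau\le4\delta\tau$.

Let $F_0=OTV^*$. By \eqref{eq:X} and \eqref{eq:tau}, the matrix in \eqref{eq:pad} differs from $F_0(B+\Delta)F_0^*$ by a matrix of norm at most
\[
4\delta\tau+(1+\delta)n\gamma\le5\delta\,\tau_k(B+\Delta)+3n\gamma ,
\]
where we used $\gamma\le\delta\le1/4$. The eigenvalues of $F_0^*F_0$ lie in $[(1-\delta)^2,(1+\delta)^2]\subseteq[e^{-3\delta},e^{3\delta}]$. Take $F$ to be $F_0\oplus I$ followed by a permutation, and use $\tau_k(B+\Delta)\le\tau_k((B+\Delta)\oplus\diag(h))$.
\end{proof}

\subsection{Main Theorem}
Let $J$ be the least nonnegative integer with $\Gamma2^J\ge n$. Then $J+1\le L$ and $2^J\le n$. For each level $0\le j\le J$ and each multiple $s\ge0$ of $2^j$, Algorithm~\ref{alg:dynamic} builds a \emph{summary} $(j,s)$. A summary is a triple $(C,\Psi,h)$, and its \emph{model} of $A_t$ at a time $t\ge s$ is the $n\times n$ matrix
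\[
\big(C+\Psi(A_t-A_s)\Psi^*\big)\oplus\diag(h).
\]
The summaries at level $J$ are exact. For $s>0$, the work of building $(j,s)$ is spread over the updates $s+1,\ldots,s+2^j$. Thus the newest finished summary of level $j$ at time $t$ is $(j,\pi_j(t))$, where
\begin{equation}\label{eq:pi}
\pi_j(t)=2^j\max\big(0,\lfloor t/2^j\rfloor-1\big),\qquad 0\le t-\pi_j(t)<2^{j+1}.
\end{equation}
A matrix $\Psi(A_t-A_s)\Psi^*$ is always computed as $(\Psi U)\diag(c_{s+1},\ldots,c_t)(\Psi U)^*$, where $U$ is the block with columns $v_{s+1},\ldots,v_t$.

\begin{algorithm}[ht]
\caption{Dynamic Eigenvalues}\label{alg:dynamic}
\DontPrintSemicolon
\SetKwProg{Fn}{Procedure}{}{}
\textbf{Preprocessing:} run $\Build(j,0)$ for $j=J,\ldots,0$, then $\Report(0)$\;
\Fn{\textnormal{\textsc{Update}}$(c_t,v_t)$}{
For each $j$, do a $2^{-j}$ fraction of the work of the running job at level $j$, if any\;
$\Report(t)$\;
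For each $j\le J$ such that $2^j$ divides $t$, start the job $\Build(j,t)$ with fresh coins\;
}
\Fn{$\Build(j,s)$}{
\lIf{$j=J$}{\Return $(A_s,I,\emptyset)$, computing $A_s$ from $A_{s-2^J}$ if $s>0$}
$s'\gets\pi_{j+1}(s)$ and $(C,\Psi,h)\gets$ summary $(j+1,s')$\;
$B\gets C+\Psi(A_s-A_{s'})\Psi^*$\;
$(C',\Phi,h')\gets\Compress(B,2^{j+2})$\;
\Return $(C',\Phi\Psi,h\cup h')$\;
}
\Fn{$\Report(t)$}{
$s\gets\pi_0(t)$ and $(C,\Psi,h)\gets$ summary $(0,s)$\;
$(V,D)\gets\Diag(C+\Psi(A_t-A_s)\Psi^*)$\;
Output the diagonal of $D$ together with $h$, sorted as $\tilde\lambda_1\ge\cdots\ge\tilde\lambda_n$\;
}
\end{algorithm}

\begin{theorem}\label{thm:main}
For any constant $\eta>0$, Algorithm~\ref{alg:dynamic} has preprocessing time $\Ot(n^{\omega+\eta})$, uses $\Ot(n^2)$ space, and has worst-case update time
\[
\Ot\big((1+b)\,n^{\omega-1+\eta}/\eps^3+nk^{\omega-1+\eta}\big).
\]
For every $b$-bit adversary and every fixed $t$, the following holds with probability at least $1-\xi$. There are $\theta_1,\ldots,\theta_n\in[1-\eps,1+\eps]$ such that, for all unitarily invariant norms simultaneously,
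\begin{equation}\label{eq:guarantee}
\nrm{\diag\big(\tilde\lambda_i-\theta_i\lambda_i(A_t)\big)}\le\eps\,\tau_k(A_t)+\xi .
\end{equation}
\end{theorem}
The proof applies Lemma~\ref{lem:compress} once per level and is given in Appendix~\ref{app:main}.

\begin{corollary}\label{cor:main}
Let $\widetilde\Lambda=\diag(\tilde\lambda_i)$. Whenever \eqref{eq:guarantee} holds:
\begin{enumerate}
\item $|\tilde\lambda_i-\lambda_i(A_t)|\le\eps|\lambda_i(A_t)|+\eps\sigma_{k+1}(A_t)+\xi$ for all $i$.
\item $|\tau_j(\widetilde\Lambda)-\tau_j(A_t)|\le2\eps\,\tau_j(A_t)+\xi$ for all $0\le j\le k$ and all norms.
\item If $\xi\le\eps$ and $A_t\ne0$, then $\nrm{\widetilde\Lambda}=(1\pm3\eps)\nrm{A_t}$ for all norms.
\end{enumerate}
\end{corollary}
\begin{proof}
The first item follows from \eqref{eq:guarantee} for the spectral norm. For the second, the singular values of $\diag(\theta_i\lambda_i(A_t))$ are within a factor $1\pm\eps$ of those of $A_t$. Now use that $\tau_j$ is $1$-Lipschitz and that $\tau_k\le\tau_j$. The third item is the case $j=0$, since a nonzero integer matrix has norm at least $1$.
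\end{proof}

Suppose the outputs are rounded, either to zero or to a signed power of $1+\eps$ with magnitude between $\xi/n$ and $n2^{\beta+3}$. This changes $\eps$ and $\xi$ by constant factors. The rounded spectrum is a histogram with $\Ot(1/\eps)$ bins, so an adversary who sees all of it has $b=\Ot(1/\eps)$. An adversary who sees one rounded norm has $b=\Ot(1)$.

The theorem also gives the singular values of a nonsymmetric matrix $M$ under updates $M\gets M+uv^\top$. Maintain $2\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$, which changes by $xx^\top-yy^\top$ with $x=(u,v)$ and $y=(u,-v)$.

\section{Comparison with the Algorithm of Adil and Saranurak \cite{AS25}}
Where it applies, the algorithm of \cite{AS25} is faster than Algorithm~\ref{alg:dynamic}, and it returns an eigenvector. Under decremental updates $\lambda_1$ cannot rise, so a stored vector is a valid answer for as long as its Rayleigh quotient stays large. This is cheap to check. Under incremental updates the quotient of a stored vector never falls, but $\lambda_1$ can rise in an unrelated direction. The difficulty is to notice when this happens, and Theorem~\ref{thm:main} does so.

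\subsection{Further Improving the Running Time for Incremental Updates}
We combine our algorithm with a simple form of the online row sampling of Cohen, Musco and Pachocki \cite{CMP16}. Sampling leaves $\Ot(n/\eps^2)$ updates. Running the power method after each of them would cost $\Ot(n^3\poly(1/\eps))$ in total, and we reduce this to matrix multiplication time.

\begin{theorem}\label{thm:incremental}
Let $A_0\succeq0$ and $A_t=A_{t-1}+v_tv_t^\top$, where the $v_t$ are nonzero and given as sparse vectors. They may be chosen by an adversary who sees all outputs. There is an algorithm that, with probability at least $1-\xi$, maintains at all times a vector $x_t\neq0$ with
\[
x_t^\top A_tx_t\ge(1-\eps)\lambda_1(A_t)\|x_t\|_2^2
\]
and uses $\Ot\big(\sum_t\nnz(v_t)+n^{\omega+\eta}/\eps^5\big)$ bit operations in total.
\end{theorem}
\begin{proof}
It suffices to obtain accuracy $O(\eps)$ for small $\eps$. Any vector is a valid answer while the matrix is zero, so assume $A_0\ne0$. Then $1\le\lambda_1(A_t)\le\tr A_t\le n2^\beta$.

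\emph{Sampling.} Let $\ell=C_2\log(n(\beta+1)/\xi)$ for a large constant $C_2$. Let $p_t$ be the least power of two that is at least
\[
\min\Big(1,\ \frac{\ell n\|v_t\|_2^2}{\eps^2\tr A_t}\Big).
\]
After $v_t$ arrives, set $\chi_t=1$ with probability $p_t$ and $\chi_t=0$ otherwise. Define
\[
\widehat A_t=A_0+\sum_{s\le t}(\chi_s/p_s)v_sv_s^\top .
\]
Each $1/p_s$ is an integer bounded by $\tr A_s$, so $\widehat A_t$ has integer entries of $O(\beta+\log n)$ bits. We always have $\sum_t\|v_t\|_2^2/\tr A_t\le\ln(n2^\beta)$, and hence $\sum_tp_t=\Ot(n/\eps^2)$. The process $\exp(\sum_{s\le t}(\chi_s-2p_s))$ is a nonnegative supermartingale. So with probability at least $1-\xi/4$ the number of sampled updates is at most some $N=\Ot(n/\eps^2)$.

We use the matrix Freedman inequality \cite{Tro11}. It says that if a symmetric $n\times n$ martingale $Y_t$ starts at zero, has differences of norm at most $R$, and has predictable quadratic variation of norm at most $\nu$, then
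\[
\Pr[\exists t:\|Y_t\|_2\ge a]\le2n\exp\Big(-\frac{a^2/2}{\nu+Ra/3}\Big).
\]
Fix a power of two $\Lambda$ and consider the differences
\[
(\chi_t/p_t-1)\,v_tv_t^\top\,\mathbf 1[\lambda_1(A_t)\le\Lambda].
\]
They form a martingale, because $A_t$ is fixed before $\chi_t$ is drawn. A difference can be nonzero only when $p_t<1$ and $\lambda_1(A_t)\le\Lambda$. Its norm is then at most
\[
\|v_t\|_2^2/p_t\le\eps^2\tr A_t/(\ell n)\le R:=\eps^2\Lambda/\ell ,
\]
and its conditional second moment is at most $Rv_tv_t^\top$. So we may take $\nu=R\Lambda$. With $a=\eps\Lambda/2$ the failure probability is at most $2ne^{-\ell/10}$. A union bound over $O(\beta+\log n)$ values of $\Lambda$ shows that, with probability at least $1-\xi/4$,
\begin{equation}\label{eq:sample}
\|\widehat A_t-A_t\|_2\le\eps\lambda_1(A_t)\quad\text{for all }t.
\end{equation}

\emph{Maintaining the vector.} Feed the sampled updates to Algorithm~\ref{alg:dynamic}, with $k=0$, $b=1$, and $\eps\xi/(8(N+1))$ in place of $\xi$. Let $\mu_t$ be its latest value of $\tilde\lambda_1$. We \emph{refresh} at time $0$, and whenever $\mu_t$ exceeds $1+\eps$ times its value at the last refresh. To refresh, form $\widehat A_t$, run $\Diag(\widehat A_t)$ with the same parameters and fresh coins, and take the column of $V$ with the largest $D_{ii}$. Its Rayleigh quotient for $\widehat A_t$ is at least $(1-4\gamma)\lambda_1(\widehat A_t)$. The same holds for its real part or its imaginary part, and we output that part.

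The outputs depend on the coins of Algorithm~\ref{alg:dynamic} only through one bit per sampled update, namely whether a refresh occurs. So the adversary, the sampler and the refresh routine together form a $1$-bit adversary. By a union bound, the first $N+1$ estimates and the refreshes among them are all correct with probability at least $1-\xi/2$. Together with \eqref{eq:sample}, this gives $\mu_t=(1\pm O(\eps))\lambda_1(A_t)$ for all $t$. If $s\le t$ is the time of the last refresh, then $A_t\succeq A_s$, and so
\[
\frac{x_t^\top A_tx_t}{\|x_t\|_2^2}\ge(1-O(\eps))\lambda_1(A_s)\ge(1-O(\eps))\mu_s\ge(1-O(\eps))\mu_t\ge(1-O(\eps))\lambda_1(A_t).
\]

\emph{Runtime Analysis.} Computing $p_t$ takes $\Ot(\nnz(v_t))$ time. The $N$ sampled updates cost $\Ot(n^{\omega+\eta}/\eps^5)$ by Theorem~\ref{thm:main}. There are $\Ot(1/\eps)$ refreshes, and each costs $\Ot(\lceil N/n\rceil n^{\omega+\eta})$.
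\end{proof}

\section{Stability of the Dynamic Algorithm}
\subsection{Finite Precision Preliminaries}
All numbers stored by Algorithm~\ref{alg:dynamic} have dyadic real and imaginary parts. This includes the entries $\pm1/\sqrt r$, because $r$ is a power of four. All sums and matrix products outside $\Diag$ are exact. The only inexact steps are $\Diag$ and the rounding of $D$, and Lemma~\ref{lem:compress} accounts for both. It remains to check that the numbers stay short.

\subsection{Stability Analysis}
\begin{lemma}\label{lem:bits}
At all times and for all outcomes of the coins, every entry of a summary and of an input to $\Diag$ has $O\big(\log n\cdot(\log^2n+\beta+\log((1+b)/\eps\xi))\big)$ bits.
\end{lemma}
\begin{proof}
We first bound the magnitudes. Each $S_G$ has unit columns, so $\|S_G\|_2\le\sqrt n$ and $\|\Phi\|_2\le2\sqrt n$. Each $\Psi$ is a product of at most $L$ such maps. Therefore
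\[
\|\Psi(A_t-A_s)\Psi^*\|_2\le Q:=(4n)^L\cdot n2^{\beta+1}.
\]
At level $J$ we have $\|C\|_2\le Q$. By Lemma~\ref{lem:diag}, going down one level gives $\|C'\|_2\le2(\|C\|_2+Q)+1$, and the new frozen eigenvalues obey the same bound. So all magnitudes are at most $2^{O(L)}Q=2^{O(\log^2n+\beta)}$.

By Lemma~\ref{lem:diag} again, each $V$ and $D$ has entries of $O(\log^2n+\beta+\log(1/\gamma))$ bits, regardless of the length of the entries of $B$. Rounding towards zero adds no bits. A sign matrix is used only if $r<n$, so it adds $O(\log n)$ bits. The same bound therefore holds for each $C'$, $h'$ and $\Phi$. Multiplying at most $L$ maps $\Phi$ increases it by a factor $O(\log n)$, and forming $B$ increases it by a constant factor.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS25} D.~Adil and T.~Saranurak. Decremental $(1+\eps)$-approximate maximum eigenvector: dynamic power method. \emph{ICALP}, 2025.
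\bibitem{AN13} A.~Andoni and H.~L.~Nguyen. Eigenvalues of a matrix in the streaming model. \emph{SODA}, 2013.
\bibitem{BCW22} A.~Bakshi, K.~L.~Clarkson and D.~P.~Woodruff. Low-rank approximation with $1/\eps^{1/3}$ matrix-vector products. \emph{STOC}, 2022.
\bibitem{BGKS23} J.~Banks, J.~Garza-Vargas, A.~Kulkarni and N.~Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found. Comput. Math.}, 2023.
\bibitem{BJWY20} O.~Ben-Eliezer, R.~Jayaram, D.~P.~Woodruff and E.~Yogev. A framework for adversarially robust streaming algorithms. \emph{PODS}, 2020.
\bibitem{BS80} J.~L.~Bentley and J.~B.~Saxe. Decomposable searching problems I: static-to-dynamic transformation. \emph{J. Algorithms}, 1980.
\bibitem{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{BNS19} J.~van den Brand, D.~Nanongkai and T.~Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. \emph{FOCS}, 2019.
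\bibitem{BNS78} J.~R.~Bunch, C.~P.~Nielsen and D.~C.~Sorensen. Rank-one modification of the symmetric eigenproblem. \emph{Numer. Math.}, 1978.
\bibitem{CMP16} M.~B.~Cohen, C.~Musco and J.~Pachocki. Online row sampling. \emph{APPROX/RANDOM}, 2016.
\bibitem{DDHK07} J.~Demmel, I.~Dumitriu, O.~Holtz and R.~Kleinberg. Fast matrix multiplication is stable. \emph{Numer. Math.}, 2007.
\bibitem{Epp94} D.~Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{J. Algorithms}, 1994.
\bibitem{FS11} G.~S.~Frandsen and P.~Sankowski. Dynamic normal forms and dynamic characteristic polynomial. \emph{Theoret. Comput. Sci.}, 2011.
\bibitem{GE95} M.~Gu and S.~C.~Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. \emph{SIAM J. Matrix Anal. Appl.}, 1995.
\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. \emph{STOC}, 2015.
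\bibitem{HJ13} R.~A.~Horn and C.~R.~Johnson. \emph{Matrix Analysis}, second edition. Cambridge University Press, 2013.
\bibitem{KW24} P.~Kacham and D.~P.~Woodruff. Faster algorithms for Schatten-$p$ low rank approximation. arXiv:2407.11959, 2024.
\bibitem{LW16} Y.~Li and D.~P.~Woodruff. Tight bounds for sketching the operator norm, Schatten norms, and subspace embeddings. \emph{APPROX/RANDOM}, 2016.
\bibitem{MM15} C.~Musco and C.~Musco. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. \emph{NeurIPS}, 2015.
\bibitem{OAI26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{Sha25} R.~Shah. Fast Hermitian diagonalization with nearly optimal precision. \emph{SODA}, 2025.
\bibitem{SW23} W.~Swartworth and D.~P.~Woodruff. Optimal eigenvalue approximation via sketching. \emph{STOC}, 2023.
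\bibitem{Tro11} J.~A.~Tropp. Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.}, 2011.
\bibitem{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.
\bibitem{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}

\appendix
\section{Bit Complexity of Diagonalization}\label{app:diag}
We use the following result of Shah \cite{Sha25}, which builds on \cite{BGKS23} and on stable fast matrix multiplication \cite{DDHK07}.

\begin{theorem}[\cite{Sha25}]\label{thm:shah}
Given an $m\times m$ Hermitian matrix $B$ and $\gamma'\in(0,1/4]$, a randomized algorithm computes $V$ and a real diagonal $D$ such that, with probability at least $1/2$,
\[
\|B-VDV^*\|_2\le\gamma'\|B\|_2\quad\text{and}\quad\|V^*V-I\|_2\le\gamma'.
\]
It uses $m^{\omega+\eta}\poly(\log(m/\gamma'))$ floating point operations with $\poly(\log(m/\gamma'))$ bits of precision.
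\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:diag}]
Apply Theorem~\ref{thm:shah} with $\gamma'=\Theta(\gamma/(m(1+\|B\|_F)))$, for a small enough implied constant. In a good run $\|D\|_2\le2\|B\|_2$. Writing $P=V^*V$, we have
\[
V^*BV-D=V^*(B-VDV^*)V+(PDP-D),
\]
which has spectral norm at most $8\gamma'\|B\|_2$. Round $V$ and $D$ to a dyadic grid of spacing $\Theta(\gamma'/m)$. This changes $V^*V-I$ and $V^*BV-D$ by $O(\gamma'(1+\|B\|_2))$ in spectral norm. Both matrices then have Frobenius norm at most $\gamma$, a condition that we test exactly with fast matrix multiplication.

Repeat $\lceil\log_2(2L/\xi)\rceil$ times and return a pair that passes the test. If none passes, return $(I,0)$. The bounds on the norms and the bit lengths hold in both cases.
\end{proof}

\section{Missing Proofs from Section~\ref{sec:main}}\label{app:main}
We prove Theorem~\ref{thm:main}. Fix $t$, and define $s_0=\pi_0(t)$ and $s_{j+1}=\pi_{j+1}(s_j)$. The output at time $t$ is computed from the summary $(0,s_0)$, and each summary $(j,s_j)$ with $j<J$ was built from $(j+1,s_{j+1})$. By \eqref{eq:pi},
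\begin{equation}\label{eq:window}
0\le t-s_j<\sum_{i=0}^j2^{i+1}<2^{j+2}.
\end{equation}
Let $Z_j$ be the model of $A_t$ given by the summary $(j,s_j)$, so that $Z_J=A_t$. Let $Z_{-1}=\diag(\tilde\lambda_i)$.

\subsection{Every Level Succeeds}
We claim that, with probability at least $1-\xi$,
\begin{equation}\label{eq:chain}
A_t=Z_J\to Z_{J-1}\to\cdots\to Z_0\to Z_{-1}.
\end{equation}
The chain involves $J+1\le L$ calls to $\Diag$. They all succeed with probability at least $1-\xi/2$. Success of the call in $\Report$ gives $Z_0\to Z_{-1}$, with $F$ equal to $V^*\oplus I$ followed by a permutation.

Fix $j<J$, and write $s=s_j$ and $w=2^{j+2}$. Let $(C,\Psi,h)$ be the summary $(j+1,s_{j+1})$. Condition on the following:
\begin{itemize}
\item the coins of the adversary and the strings it received before time $s$;
\item the coins of the summaries $(i,s_i)$ with $i>j$;
\item the coins of the call to $\Diag$ inside $\Build(j,s)$.
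\end{itemize}
These determine the first $s$ updates, the matrices $\Psi$, $B$ and $V$, and the groups. No output before time $s$ uses the summary $(j,s)$. So under this conditioning its sign matrices $S_G$ still have independent uniform entries.

The updates $s+1,\ldots,s+w$ are now determined by the $w$ strings received at the times $s,\ldots,s+w-1$. Hence the subspace
\[
\calU=\operatorname{span}(\Psi v_{s+1},\ldots,\Psi v_{s+w})
\]
belongs to a family of at most $2^{bw}$ subspaces, and this family does not depend on the $S_G$. Apply Fact~\ref{fact:embed} with $\rho=2^{-bw}\xi/(2nL)$, which our choice of $r(w)$ allows. Take a union bound over the family and over the at most $n$ groups. With probability at least $1-\xi/(2L)$, every $S_G$ is a $\delta$-embedding of the subspace $\calU_G$ that actually occurs.

By \eqref{eq:window}, the matrix $\Delta=\Psi(A_t-A_s)\Psi^*$ has range in $\calU$. By the definition of the models,
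\[
Z_{j+1}=(B+\Delta)\oplus\diag(h),\qquad Z_j=(C'+\Phi\Delta\Phi^*)\oplus\diag(h\cup h').
\]
So Lemma~\ref{lem:compress} gives $Z_{j+1}\to Z_j$. A union bound over $j$ proves \eqref{eq:chain}.

\subsection{Adding up the Errors}
Assume \eqref{eq:chain}. After $i$ arrows, write the current matrix as $F_iA_tF_i^*+E_i$, where $F_i$ is the product of the matrices $F$ of these arrows. Then $e^{-3\delta i}I\preceq F_i^*F_i\preceq e^{3\delta i}I$. Fix a norm, and put $\tau=\tau_k(A_t)$ and $x_i=\nrm{E_i}$, so that $x_0=0$. By Fact~\ref{fact:norms}, the value of $\tau_k$ at the current matrix is at most $e^{3\delta i}\tau+x_i$. Therefore
\[
x_{i+1}\le e^{3\delta}x_i+5\delta(e^{3\delta i}\tau+x_i)+3n\gamma\le e^{8\delta}x_i+5\delta e^{3\delta i}\tau+3n\gamma .
\]
There are at most $L$ arrows, and $e^{8\delta L}\le3/2$ by \eqref{eq:params}. Unrolling the recurrence gives
\[
x_{J+1}\le Le^{8\delta L}(5\delta\tau+3n\gamma)\le\eps\tau+\xi .
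\]
By Ostrowski's theorem, $\lambda_i(F_{J+1}A_tF_{J+1}^*)=\theta_i\lambda_i(A_t)$ with $\theta_i\in[e^{-3\delta L},e^{3\delta L}]\subseteq[1-\eps,1+\eps]$. These $\theta_i$ do not depend on the norm. The Lidskii--Mirsky inequality now gives \eqref{eq:guarantee}.

\subsection{Running Time}
By Lemma~\ref{lem:bits} all numbers have $\Ot(1)$ bits. (We may assume $b\le n$, since otherwise $J=0$ and $b$ plays no role.) Consider $\Build(j,s)$ with $j<J$, and let
\[
M=\min(n,\ k+\Gamma2^{j+1}).
\]
The matrix $C$ of the parent summary has dimension at most $M$. This follows from \eqref{eq:dim} if $j+1<J$, and from the choice of $J$ otherwise. The block of updates between $s'$ and $s$ has fewer than $2^{j+2}\le\Gamma2^j\le M$ columns.

Forming $B$, $\Phi$ and $\Phi\Psi$ thus takes a constant number of products of the kind described in Section~\ref{sec:fmm}. The call to $\Diag$ takes $\Ot(M^{\omega+\eta})$ time, and copying $h$ takes $\Ot(n)$. So the job costs $\Ot(nM^{\omega-1+\eta})$ in the worst case, and it is spread over $2^j$ updates.

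If $k\ge\Gamma2^j$, then $M\le3k$ and the whole job costs $\Ot(nk^{\omega-1+\eta})$. Otherwise $M\le3\Gamma2^j$, and the cost per update is
\[
\Ot\Big(n\cdot\frac{M}{2^j}\cdot M^{\omega-2+\eta}\Big)=\Ot(\Gamma n^{\omega-1+\eta}).
\]
A job at level $J$ costs $\Ot(n^{\omega+\eta})$ and is spread over $2^J\ge n/\Gamma$ updates, which gives the same bound. The procedure $\Report$ works in dimension at most $\min(n,k+\Gamma)$ with at most one pending update, so it obeys the sum of the two bounds. Adding over at most $L$ levels and substituting $\Gamma=\Ot((1+b)/\eps^3)$ gives the stated update time.

Preprocessing runs one job per level and takes $\Ot(n^{\omega+\eta})$ time. By \eqref{eq:pi}, the algorithm only ever needs a constant number of recent summaries per level and the last $O(2^J)=O(n)$ updates. The space is therefore $\Ot(n^2)$. This completes the proof of Theorem~\ref{thm:main}. \qed

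\section{High Accuracy Requires Quadratic Time}\label{app:omv}
The following routine reduction shows that a polynomial dependence on $1/\eps$ cannot be avoided, assuming the OMv conjecture. By \cite{HKNS15}, the conjecture rules out the following for every constant $c>0$: preprocess $M\in\{0,1\}^{n\times n}$ in polynomial time, and then, for $n$ pairs $u,v\in\{0,1\}^n$ arriving online, decide whether $u^\top Mv>0$, in total time $O(n^{3-c})$ and with error probability at most $1/3$.

\begin{proposition}
Assume the OMv conjecture, and let $0\le a<c/5$ with $c<1$. No algorithm with preprocessing time $\poly(n/\eps)$ maintains a $1\pm\eps$ approximation of $\|A_t\|_2$ under rank-one updates in amortized time $\Ot(n^{2-c}\eps^{-a})$. This holds even for an oblivious adversary and success probability $2/3$ per output.
\end{proposition}
\begin{proof}
Let $A_0=\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$, so that $\|A_0\|_2\le n$. Given $z=(u,v)\ne0$, add $3n^3zz^\top$ to obtain a matrix $A$, read the estimate, and undo the update. Put $q=3n^3\|z\|_2^2\in[3n^3,6n^4]$. Note that $\|A\|_2=\lambda_1(A)\le7n^4$.

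If $u^\top Mv\ge1$, the Rayleigh quotient of $z$ shows that $\lambda_1(A)\ge q+1/n$. If $u^\top Mv=0$, consider a unit vector whose component orthogonal to $z$ has length $y$. Its Rayleigh quotient is at most
\[
q(1-y^2)+2ny+ny^2\le q+\frac{n^2}{q-n}\le q+\frac1{2n}.
\]
So $\eps=n^{-5}/100$ separates the two cases. Taking the median of $O(\log n)$ independent copies answers all $n$ queries in time $\Ot(n^{3-c+5a})$, which contradicts the conjecture.
\end{proof}
\end{document}
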